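\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cT}{\mathcal T}
\newcommand{\cN}{\mathcal N}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The Inverse-Square Rotator Chain]{Discrete Trace Identities and Asymptotic Freedom of the Inverse-Square Rotator Chain}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The plane rotator (XY) chain with inverse-square couplings is disordered at every temperature. Renormalization group calculations going back to 1976 predict that it is asymptotically free, with a correlation length exponential in the inverse temperature $\beta$. We prove this prediction, including the power of $\beta$ in front of the exponential. The correlation length is of order $\beta^{-1}e^{\pi^2\beta}$, the susceptibility is of order $\beta^{-2}e^{\pi^2\beta}$, and the two-point function follows the two-loop renormalization flow at all distances up to the correlation length. The proof treats a spin configuration as the trace of a harmonic map of the half-plane. An exact discrete trace identity and integration by parts lead to a differential equation for this map, which we follow through all scales.
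\end{abstract}

\maketitle

\section{Introduction}

Among one-dimensional ferromagnets, those whose couplings decay like the inverse square of the distance lie on the border between order and disorder. The Ising chain with these couplings has a phase transition \cite{FS}; see \cite{Bh} for recent work on its critical point. Spins $\sigma_x$ that take values in the unit circle behave differently. With the Gibbs weight
\begin{equation}\label{eq:model}
\exp\Big(\beta\sum_{x<x'}\frac{\sigma_x\cdot\sigma_{x'}}{(x-x')^2}\Big)
\end{equation}
there is no long range order, and the two-point function $G(d)=\E\,\sigma_0\cdot\sigma_d$ eventually decays like the coupling \cite{SZ}. The basic quantitative problem is to find the distance $\xi$ at which order is lost, and the size of the susceptibility $\chi=\sum_dG(d)$, when $\beta$ is large.

In 1976, Kosterlitz \cite{Ko} computed the renormalization group flow of such chains to one loop. His calculation predicts that the effective temperature grows with the scale, a behavior known as asymptotic freedom, and that $\log\xi\sim\pi^2\beta$. The question later acquired a second meaning. The continuous-time version of \eqref{eq:model} describes a metallic island coupled to a lead \cite{AES,HZ}, and $1/\xi$ is then the charging energy that survives at large conductance. Several different powers of $\beta$ were proposed for the factor in front of the exponential \cite{PZ,WG,HZ}. Lukyanov and Zamolodchikov \cite{LZ} proposed an exact solution, which has been tested numerically \cite{LW}. For the chain, the two-loop flow on which it rests predicts $\xi\asymp\beta^{-1}e^{\pi^2\beta}$.

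The standard rigorous tools fall well short of this. The infrared bound \cite{FILS} gives $\chi\ge c\beta^{-1}e^{\pi^2\beta/2}$, while the method of McBryan and Spencer \cite{MS}, combined with a Simon inequality \cite{AS}, gives $\chi\le e^{C\beta\log\beta}$. We know of no earlier proof even of the leading exponential rate.

In this paper, we prove the two-loop prediction up to constant factors. With $\xi=\beta^{-1}e^{\pi^2\beta}$, Theorem \ref{thm:main} states that
\[
\pi^2\beta\,G(d)=\log\frac{\xi}{d}+\log\log\frac{e\xi}{d}+O(1)\quad(1\le d\le\xi),
\qquad
\chi\asymp\frac{e^{\pi^2\beta}}{\beta^2},
\]
uniformly for large $\beta$. The result concerns the lattice chain \eqref{eq:model}. We do not treat continuous time or spins with more than two components.

Our starting point is an idea of Urschel and Zikatanov \cite{UZ}. In their study of Tutte's spring embeddings, they compared the inverse-square energy of a planar drawing of a cycle with the energy of its harmonic extension to the interior, and used the circular drawing as the reference configuration. A configuration of \eqref{eq:model} is a planar drawing of $\Z$, and its energy is the same inverse-square form. We therefore study its harmonic extension $u$ to the upper half-plane, whose value at height $y$ is the magnetization at scale $y$. An equivalence of energies up to constants would change the exponential rate. We use instead an exact trace identity for circular drawings, a discrete form of Douglas's formula \cite{Do}. Rotating the spins by angles read off from such a drawing expresses $|\nabla u|^2$ through $|u|^2$ and one further field. Together with Green's formula, this closes into the two-loop equation.

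Several other ingredients have precedents. Circular drawings are the instantons of Korshunov \cite{Kor}. Garban \cite{Ga} used a planar extension to study integer-valued long-range chains. Integration by parts along local rotations goes back to \cite{Me,AS}, and was combined with infrared bounds in \cite{BFLLS} to justify low temperature expansions. We derive concentration from it in the manner of Stein's method \cite{Ch}.

The paper is organized in the following way. Section 2 defines the model and proves the trace identities. Section 3 shows that horizontal averages of $|u|^2$ follow the two-loop flow. Section 4 deduces the estimates for $G$ and $\chi$. Three technical lemmas are proved in the appendix.

\section{The Rotator Chain and Its Harmonic Extension}

This section fixes notation, records the classical inequalities that we use, and derives the identities on which the rest of the paper depends.

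\subsection{Definitions and Notation}

Consider \eqref{eq:model} on cycles of even length with periodized couplings, and fix any weak limit point as the length tends to infinity. This is a Gibbs state on $\Z$, invariant under translations and rotations. It defines $G$ and $\chi$. It is convenient to shift the lattice by an independent uniform variable in $[0,1)$, so that the fields below are stationary under real translations. Sums over $x,x'$ run over the shifted lattice, $\E$ includes the shift, and $\|\cdot\|_p$ is the $L^p$ norm of a random variable. The symbols $C$, $c$, $O(\cdot)$ and $\lesssim$ refer to absolute constants, and $\beta$ is always sufficiently large. We set
\[
R=2\pi^2\beta,\qquad X_x=\sqrt R\,\sigma_x=\sqrt R\,(\cos\phi_x,\sin\phi_x),\qquad X(f)=\sum_xf(x)X_x .
\]
For $q,q'\in\mathbb C^2$, let $q\cdot q'=q_1q_1'+q_2q_2'$, $q\wedge q'=q_1q_2'-q_2q_1'$, $q^\perp=(-q_2,q_1)$ and $|q|^2=q\cdot\bar q$. Inside a sum over $x\ne x'$, a prime denotes evaluation at $x'$.

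The inverse-square Laplacian has symbol $e(k)=\sum_{d\neq0}(1-\cos kd)/d^2=k(2\pi-k)/2$ on $[0,2\pi]$. Its potential kernel is
\begin{equation}\label{eq:K}
K(d)=\int_0^{2\pi}\frac{1-\cos kd}{e(k)}\frac{dk}{2\pi}=\frac1{\pi^2}\int_0^{2\pi|d|}\frac{1-\cos s}{s}\,ds=\frac{\log|d|+\mathrm{const}}{\pi^2}+O(d^{-2}),
\end{equation}
where the last equality is for $d\ne0$.

\begin{proposition}\label{prop:known}
Let $f$ be finitely supported.
\begin{enumerate}
\item $G(d)$ is non-negative and non-increasing for $d\ge0$.
\item If $f$ is $\mathbb R^2$-valued and $\sum f=0$, then
$\E\exp\big(\sum f(x)\cdot X_x\big)\le\exp\big(\pi^2\int_0^{2\pi}\frac{|\hat f(k)|^2}{e(k)}\frac{dk}{2\pi}\big)$.
\item If $f\ge0$ and $Y$ is a coordinate of $X(f)$, then $\E e^{sY}\le e^{s^2\E Y^2/2}$ for all real $s$.
\end{enumerate}
\end{proposition}

These statements hold for each value of the shift. The first two follow from reflection positivity, the second being Gaussian domination \cite{FILS}. The third follows from the Lee--Yang theorem for plane rotators \cite{SF,DN} by Newman's inequality \cite{Ne}.

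\subsection{Integration by Parts}

The formal Hamiltonian is $H=-\frac1{4\pi^2}\sum_{x\ne x'}X\cdot X'/(x-x')^2$. For a complex function $g$, let $\delta_g=\sum_xg(x)\,\partial/\partial\phi_x$, so that $\delta_gX_x=g(x)X_x^\perp$. The first two variations of $H$ are
\begin{equation}\label{eq:var}
J(g)=-\frac1{4\pi^2}\sum_{x\ne x'}\frac{g-g'}{(x-x')^2}X\wedge X',\qquad
\delta_fJ(g)=\frac1{4\pi^2}\sum_{x\ne x'}\frac{(f-f')(g-g')}{(x-x')^2}X\cdot X' .
\end{equation}
If $\Phi$ is a $C^1$ function of the spins with $\sum_x\|\partial\Phi/\partial\phi_x\|_\infty<\infty$, then
\begin{equation}\label{eq:ward}
\E\,[\Phi J(g)]=\E\,[\delta_g\Phi].
\end{equation}
For finitely supported $g$ this is the Gibbs property. It extends to any $g=O(1/|x|)$ with increments $O(x^{-2})$, since a smooth cutoff at distance $N$ changes $J(g)$ by at most a multiple of $N^{-1}\log N$, uniformly in the spins. If $\Phi$ is rotation invariant, a constant may also be added to $g$.

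\subsection{Discrete Trace Identities}

For $z=a+iy$ with $y\ge1$, define the Poisson kernel and the circular drawing of the line seen from $z$ by
\[
P(x)=P_z(x)=\frac{y}{\pi|x-z|^2},\qquad b(x)=b_z(x)=\frac{x-z}{x-\bar z}.
\]
They are related by
\begin{equation}\label{eq:trace}
\frac{b-b'}{x-x'}=\frac{2iy}{(x-\bar z)(x'-\bar z)},\qquad\text{and hence}\qquad\frac{|b-b'|^2}{(x-x')^2}=4\pi^2PP' .
\end{equation}
Thus the inverse-square energy density of a circular drawing is a product of two Poisson kernels.

Let $\partial=2iy\,\partial_z=y\partial_y+iy\partial_a$, let $\bar\partial$ be its conjugate, and let $\cD=y^2\Delta$. The harmonic extension of the spins is $u=X(P)$, and its scaled gradient is $v=\partial u=X(P\bar b)$. We use the rotation invariant fields
\[
r=|u|^2,\qquad \ell=u\cdot v,\qquad F=u\wedge\bar v,\qquad\psi=v\wedge\bar v,\qquad J=J(b),
\]
together with
\[
\Theta=\frac{2iy}{4\pi^2}\sum_{x\ne x'}\frac{X\wedge X'}{(x-z)(x'-\bar z)(x-x')},\qquad W=\bar\partial\Theta,\qquad D=R\sum_xP(x)^2\lesssim\frac Ry .
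\]
The series for $\Theta$ converges absolutely, and $|\Theta|\lesssim R\log(2y)$. Exchanging $x$ and $x'$ shows that $\Theta$, like $\psi$, is purely imaginary.

\begin{proposition}\label{prop:id}
The following hold.
\begin{enumerate}
\item $\partial r=2\ell$, $\ \cD r=2|v|^2$, $\ r|v|^2=|\ell|^2+|F|^2$, and $r\psi=2i\Im(\ell F)$.
\item $\cD\Theta=\psi$ and $J=F-W$.
\item $\delta_b\bar J=r-D$, $\ \delta_b\bar F=r-|v|^2$, $\ \delta_br=-2F$, and $\delta_b\ell=-\psi$.
\item $\mathbb P(|\Theta|>r/2+\lambda)\le2e^{-\lambda}$ for all $\lambda>0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The first two identities in (1) hold because $u$ is harmonic. The other two follow by writing $v$ in the basis $u,u^\perp$.

For (2), put $g=1/(x-z)$, so that $g-\bar g=2\pi iP$ and $yg^2=\pi P\bar b$. We have
\[
\frac{2iy\,g\bar g'}{x-x'}=\frac{g-\bar g'}{x-x'}+g\bar g'.
\]
The first term on the right is harmonic in $z$, and $\cD(g\bar g')=4\pi^2P\bar b\,P'b'$. Hence $\cD\Theta=\psi$. Applying $\bar\partial$ instead, and using \eqref{eq:trace} in the definition of $J$, we get
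\[
W+J=\frac{2iy}{4\pi^2}\sum_{x\ne x'}\Big[\frac{\bar g'^2-\bar g\bar g'}{x-x'}-g\bar g'^2\Big]X\wedge X'
=\frac{2iy}{4\pi^2}\sum_{x,x'}(\bar g-g)\,\bar g'^2\,X\wedge X'=u\wedge\bar v .
\]

The first identity in (3) follows from \eqref{eq:var} and \eqref{eq:trace}. The others follow from $\delta_bu=\bar v^\perp$ and $\delta_bv=u^\perp$.

For (4), write $b=e^{i\alpha}$ with $|\alpha|\le\pi$. Replacing $\phi$ by $\phi\pm\alpha$ changes $H$ by
\[
\frac1{4\pi^2}\sum_{x\ne x'}\frac{(1-\cos(\alpha-\alpha'))\,X\cdot X'\mp\sin(\alpha-\alpha')\,X\wedge X'}{(x-x')^2}=\frac{r-D}2\pm i\Theta .
\]
Here we used \eqref{eq:trace}, after replacing $\sin(\alpha-\alpha')$ by $(b\bar b'-1)/i$, which is allowed by antisymmetry. The Gibbs property and the cutoff used for \eqref{eq:ward} give $\E\exp(-(r-D)/2\mp i\Theta)=1$. Since $D\ge0$, Markov's inequality proves (4).
\end{proof}

We measure height by $t=\log y$, and write $\cT=\frac{d^2}{dt^2}-\frac d{dt}$. Let $M(t)=\E r$ and $S(t)=\E|v|^2$. Averaging over the shift and using stationarity gives
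\begin{equation}\label{eq:M}
M(t)=R\sum_{d\in\Z}P_{2iy}(d)\,G(d),\qquad\cT M=2S .
\end{equation}
In particular, $M$ is a bounded convex function of $y\ge1$, and so is non-increasing.

Finally, if $\rho$ is a finite positive measure on $\mathbb R$ and $p\ge1$, then
\begin{equation}\label{eq:LY}
|f|\le\int P_{a+iy}\,\rho(da)\quad\Longrightarrow\quad\|X(f)\|_p\lesssim\rho(\mathbb R)\sqrt{pM(t)} .
\end{equation}
To see this, split the real and imaginary parts of $f$ into positive and negative parts, and apply Proposition \ref{prop:known}(3). Since $G\ge0$, the variance of $X(f)$ is monotone in $f\ge0$, so Minkowski's inequality bounds the four variances. Conditioning on the shift costs only a constant factor, because $P_{z+s}\asymp P_z$ for real $|s|\le1$.

\section{The Harmonic Extension Across Scales}

The aim of this section is to show that $r$ follows the solution $\mu=\mu(t)$ of the two-loop equation $\dot\mu=-2-4/\mu$ with $\mu(0)=R$. Explicitly,
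\begin{equation}\label{eq:mu}
\frac{\mu}2-\log(\mu+2)=\frac R2-\log(R+2)-t .
\end{equation}
Put $Z=r-\mu$. At a single point, $Z$ fluctuates by an amount of order one, which is much larger than the two-loop term $4/\mu$. We therefore average over horizontal windows of width $L\gg y$. For a field $\Phi$ on the half-plane and a function $\Psi$ on the lattice, let
\[
\av\Phi=\av{\Phi}_L(t)=\int\Phi(a+ie^t)P_{iL}(a)\,da,\qquad
[\Psi]=\frac{\sum_xP_{iL}(x)\Psi(x)}{\sum_xP_{iL}(x)} .
\]
Two integrations by parts in $a$ give
\begin{equation}\label{eq:window}
\av{\cD\Phi}=\cT\av\Phi+O\big((y/L)^2\av{|\Phi|}\big).
\end{equation}

\subsection{Estimates on a Window}

We need three probabilistic estimates, whose proofs are in the appendix. The first says that large gradients are rare inside a wide window.

\begin{lemma}\label{lm:mom}
For $y\ge R^2$, $L\ge1$, and integers $d\ge1$ and $p\ge4$,
\begin{align*}
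\big\|\av{|v|^8}^{1/4}\big\|_p&\lesssim\log p+p^2(y/L)^{1/8},\\
\big\|\big[|X_{x+d}-X_x|^8\big]^{1/4}\big\|_p&\lesssim\log(2d)\big(\log p+p^2(d/L)^{1/8}\big).
\end{align*}
\end{lemma}

By \eqref{eq:ward}, a field of the form $BJ-\delta_bB$ has mean zero. By Proposition \ref{prop:id}(3), the choices $B=\bar F,\bar J,Z\bar F,\ell$ give
\begin{align*}
\cN_1&=\bar FJ-r+|v|^2,&\cN_2&=|J|^2-r+D,\\
\cN_3&=Z\bar FJ-Z(r-|v|^2)+2|F|^2,&\cN_4&=\ell J+\psi .
\end{align*}
The second estimate says that these fields are also small on average over a window.

\begin{lemma}\label{lm:noise}
There is an absolute constant $C_1\ge1$ such that, if $L\ge y\ge R^2$, $\mu(t)\ge1$ and $M(t)\le2\mu(t)$, then $\|\av{\cN_j}\|_p\lesssim(p\mu)^{C_1}(y/L)^{1/4}$ for $j=1,\dots,4$ and all $p\ge1$.
\end{lemma}

We now fix $\kappa=100(C_1+1)$ and define
\[
L(t)=\mu(t)^\kappa e^t,\qquad Y(t)=2\big(L(t)+e^t\big),\qquad t_-=2\log R,\qquad t_0=\log Y(t_-).
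\]
Let $t_*$ be given by $\mu(t_*)=\mu_*$. Here $\mu_*$ is a large absolute constant, on which the other constants in this section do not depend. The functions $L$ and $Y$ are increasing on $[t_-,t_*]$, and $t_0=O(\log R)$. The third estimate covers the first scales, where spin wave theory is accurate.

\begin{lemma}\label{lm:base}
There is an absolute constant $A_0$ such that, for $t_-\le t\le t_0$, $L\ge L(t)$ and $p=\lceil R^2\rceil$,
\[
\|\av Z\|_p+\|\av\Theta\|_p\le A_0 .
\]
Moreover, $R\,G(d)=R-2\log d+O(1)$ for $1\le d\le R^4$.
\end{lemma}

\subsection{The Two-Loop Equation}

The next step is deterministic. Fix $t\in[t_0,t_*]$, put $t_1=t+2\log\mu(t)$, and use the single window width $L=L(t)$ at all heights $e^\tau$ with $\tau\in[t_0,t_1]$. On this interval,
\begin{equation}\label{eq:range}
\mu(\tau)\ge\mu(t)/2\qquad\text{and}\qquad Le^{-\tau}\ge\mu(\tau)^{\kappa/2}.
\end{equation}
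We measure errors by
\[
m=1+|Z|+|\Theta|+|\ell|+|W|+|v|,\qquad\Lambda(\tau)=\av{m^4}+\mu\sum_{j=1}^4|\av{\cN_j}| .
\]

\begin{lemma}\label{lm:flow}
There is a deterministic positive measure $\nu$ on $[t_0,t_1]$, with $\int\mu^{1/8}d\nu\le1$, such that for every spin configuration
\[
|\av Z(t)-\av Z(t_0)|+|\av\Theta(t)-\av\Theta(t_0)|\le\int\Lambda\,d\nu .
\]
\end{lemma}

\begin{proof}
Write $\simeq$ for equality up to $O(\Lambda\mu^{-1/2})$. By Proposition \ref{prop:id}(1),
\[
|F|^2=\mu|v|^2+Z|v|^2-|\ell|^2,\qquad|F|\le\mu^{1/2}m^{3/2},\qquad\mu\psi=2i\Im(\ell F)-Z\psi .
\]
Since $|\psi|\le m^2$, the last identity gives $|\psi|\lesssim m^3\mu^{-1/2}$.

Substituting $J=F-W$, we have $\cN_3=(Z+2)|F|^2-Z\bar FW-Z(\mu+Z-|v|^2)$. We divide by $\mu$ and average, obtaining
\begin{equation}\label{eq:w1}
\av{(Z+2)|v|^2-Z}\simeq0 .
\end{equation}
Expanding $|W|^2=|F-J|^2$ gives the exact identity
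\[
\mu(|v|^2-1)=|\ell|^2+|W|^2-\big((Z+2)|v|^2-Z\big)+D+2\Re\cN_1-\cN_2 .
\]
As $D\lesssim1/R$, it follows that
\begin{equation}\label{eq:w2}
\mu\av{|v|^2-1}\simeq\av{|\ell|^2}+\av{|W|^2}.
\end{equation}
In particular $\av{|v|^2}\simeq1$, and then \eqref{eq:w1} reads $\av{Z(|v|^2-1)}\simeq-2$.

We next compute the right side of \eqref{eq:w2}. Since $\cD\mu=\ddot\mu-\dot\mu$ and $\ddot\mu=O(\mu^{-2})$,
\begin{equation}\label{eq:DZ}
\cD Z=2(|v|^2-1)-4/\mu+O(\mu^{-2}).
\end{equation}
The identity $\cD(Z^2)=2|\partial Z|^2+2Z\,\cD Z$ and \eqref{eq:window} now give $\av{|\partial Z|^2}\simeq4+\frac12\cT\av{Z^2}$. We also have $2\ell=\partial Z-2-4/\mu$ and $\cD|\Theta|^2=2|W|^2+2\bar\Theta\psi$. With $f=\av Z$, so that $\dot f=\av{\Re\partial Z}$, we conclude that
\begin{equation}\label{eq:w3}
\av{|\ell|^2}\simeq2+\tfrac18\cT\av{Z^2}-\dot f,\qquad\av{|W|^2}\simeq\tfrac12\cT\av{|\Theta|^2}.
\end{equation}
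Insert \eqref{eq:w2} and \eqref{eq:w3} into the average of \eqref{eq:DZ}. The constant $2$ in \eqref{eq:w3} cancels the two-loop term $4/\mu$, and what remains is
\begin{equation}\label{eq:flowZ}
\cT f=\mu^{-1}\big(\cT\av{\tfrac14Z^2+|\Theta|^2}-2\dot f\,\big)+O(\Lambda\mu^{-3/2}).
\end{equation}

For $\Theta$, we use $\ell F=\ell W+\cN_4-\psi$, which gives $\mu\psi=2i\Im(\ell W+\cN_4)-(Z+2)\psi$. The inequality $2|\ell W|\le\mu^{1/4}|W|^2+\mu^{-1/4}|\ell|^2$ and \eqref{eq:w3} then yield
\begin{equation}\label{eq:flowT}
|\cT\av\Theta|\le\tfrac12\mu^{-3/4}\,\cT\av{|\Theta|^2}+C\Lambda\mu^{-5/4}.
\end{equation}

It remains to integrate. Let $w(\tau)=e^{-\tau}(e^{\min(\tau,t)}-e^{t_0})$. Every smooth function $h$ satisfies
\[
h(t)-h(t_0)=w(t_1)\dot h(t_1)-\int_{t_0}^{t_1}w\,\cT h\,d\tau .
\]
Moreover $0\le w\le1$, $w(t_0)=0$, $w(t_1)\le\mu(t)^{-2}$, and $|\dot w|\le e^{-|\tau-t_0|}+e^{-|\tau-t|}$. We apply this formula to $h=f$ and to $h=\av\Theta$. Each explicit term on the right of \eqref{eq:flowZ} and \eqref{eq:flowT} has the form $\mu^{-\alpha}\dot\Phi$, with $\alpha\in\{3/4,1\}$ and $|\Phi|\lesssim\Lambda$. One integration by parts therefore proves the inequality, with
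\[
\nu=C\Big(\mu^{-5/4}+\big(e^{-|\tau-t_0|}+e^{-|\tau-t|}\big)\mu^{-3/4}\Big)d\tau+C\mu(t)^{-2}\,\delta_{\{t_1\}},
\]
where the last term is a point mass. Since $|\dot\mu|\ge2$, we have $\int\mu^{1/8}d\nu\lesssim\mu_*^{-1/8}$, which is at most $1$ for large $\mu_*$.
\end{proof}

\subsection{Propagation Through All Scales}

Lemma \ref{lm:flow} controls window averages in terms of $\Lambda$. Conversely, Green's formula controls $\Lambda$ in terms of window averages at lower heights. Combining the two gives the main estimate of the paper.

\begin{theorem}\label{thm:flow}
Let $A=eA_0+1$ and $\varepsilon_t=\big(|\av Z_{L(t)}(t)|+|\av\Theta_{L(t)}(t)|-A\big)_+$. Then, for $t_-\le t\le t_*$,
\[
\E\,\varepsilon_t\le\exp\big(-\mu(t)^{3/2}\big),\qquad\text{and consequently}\qquad|M(t)-\mu(t)|\le A+1 .
\]
\end{theorem}

\begin{proof}
We use the following form of Markov's inequality: if $V\ge0$ and $\|V\|_p\le s/e$, then $\E(V-s)_+\le se^{-p}$. Together with Lemma \ref{lm:base}, it proves the theorem for $t\le t_0$.

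Now let $t>t_0$, and assume the theorem on $[t_-,t-1]$. Lemmas \ref{lm:base} and \ref{lm:flow} give
\begin{equation}\label{eq:step}
\E\,\varepsilon_t\le Ae^{-R^2}+\sup_{t_0\le\tau\le t_1}\E\big(\Lambda(\tau)-\mu(\tau)^{1/8}\big)_+ .
\end{equation}
Fix $\tau\in[t_0,t_1]$, and write $y=e^\tau$, $\mu=\mu(\tau)$ and $p=\lceil\mu^2\rceil$. The induction hypothesis and the monotonicity of $M$ show that $M(\tau)\le2\mu$. By Lemma \ref{lm:noise} and \eqref{eq:range}, we have $\mu\|\av{\cN_j}\|_p\lesssim1$.

To bound $m$, define $s$ by $Y(s)=y$, and put $y'=e^s$. Then $t_-\le s\le t-1$, and both $\log(y/y')$ and $\mu(s)-\mu$ are $O(\log\mu)$. Let $\Phi$ be $r$ or $\Theta$. It is bounded on the line of height $y'$, grows at most logarithmically above it, and satisfies $|\cD\Phi|\le2|v|^2$. Hence, above this line,
\[
\Phi(z)=h(z)-\int\Gamma(z,\zeta)\,\Delta\Phi(\zeta)\,d^2\zeta,
\]
where $h$ is the Poisson integral of the values of $\Phi$ at height $y'$, and $\Gamma$ is the Green function of that half-plane.

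At height $y/2=y'+L(s)$, the values of $h$ are translates of $\av\Phi_{L(s)}(s)$. We apply Poisson's formula again from that height. At height $y$, it bounds $y|\nabla h|$, as well as $|h-\mu(s)|$ if $\Phi=r$ and $|h|$ if $\Phi=\Theta$, by $C(A+\tilde\varepsilon)$. Here $\tilde\varepsilon$ is an average of translates of $\varepsilon_s$. The explicit formula for $\Gamma$ gives, with $\eta=\Im\zeta$,
\[
\big(\Gamma+y|\nabla_z\Gamma|\big)\frac{d^2\zeta}{\eta^2}\lesssim k_z(d\zeta):=\frac{y\,\mathbf 1_{\eta>y'}\,d^2\zeta}{\eta\,|z-\zeta|\,|z-\bar\zeta|}.
\]
The measure $k_z$ has mass $O(\log\mu)$, and $\int(\eta/y)^{1/8}dk_z\lesssim1$. Since $2\ell=\partial r$ and $W=\bar\partial\Theta$, we obtain
\[
m\lesssim\log\mu+\tilde\varepsilon+|v|+\omega,\qquad\omega(z)=\int|v(\zeta)|^2\,k_z(d\zeta).
\]
By Minkowski's inequality, stationarity, Lemma \ref{lm:mom} and \eqref{eq:range},
\[
\big\|\av{\omega^4}^{1/4}\big\|_{4p}\lesssim\int\big(\log p+p^2(\eta/L)^{1/8}\big)dk_z\lesssim\log^2\mu .
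\]
Lemma \ref{lm:mom} also bounds $\av{|v|^4}$. Thus $\Lambda\le C\av{\tilde\varepsilon^4}+V$ with $\|V\|_p\lesssim\log^8\mu$, and so
\begin{equation}\label{eq:Lam}
\E(\Lambda-\mu^{1/8})_+\le C\,\E\,\varepsilon_s^4+\mu^{1/8}e^{-\mu^2}.
\end{equation}

By \eqref{eq:LY} and Proposition \ref{prop:id}(4), $\|\varepsilon_s\|_q\lesssim q\mu(s)$ for all $q\ge1$. Splitting at the level $C\mu(s)^3$ gives
\[
\E\,\varepsilon_s^4\lesssim\mu(s)^9\,\E\,\varepsilon_s+\mu(s)^{12}e^{-\mu(s)^2}\lesssim\mu(s)^9\exp\big(-\mu(s)^{3/2}\big).
\]
Since $\mu(s)\ge\mu(t)+2$, the right side is at most $C\mu(t)^9e^{-3\sqrt{\mu(t)}}\exp(-\mu(t)^{3/2})$. We also have $R\ge\mu(t)$ and $\mu\ge\mu(t)/2$. For large $\mu_*$, \eqref{eq:step} and \eqref{eq:Lam} therefore give $\E\,\varepsilon_t\le\exp(-\mu(t)^{3/2})$, which completes the induction. The bound on $M$ follows because $\E\av Z=M-\mu$.
\end{proof}

\section{Correlation Length and Susceptibility}

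We now return from the half-plane to the chain. From here on $\mu_*$ is fixed, and constants may depend on it. With $\xi=\beta^{-1}e^{\pi^2\beta}$, equation \eqref{eq:mu} and Theorem \ref{thm:flow} give
\begin{equation}\label{eq:end}
e^{t_*}\asymp\xi,\qquad M(t_*)\asymp1 .
\end{equation}

\subsection{Scales Beyond the Correlation Length}

Past $t_*$ there is no small parameter. A single integration by parts nevertheless shows that the magnetization decays as it would for independent blocks of length $\xi$.

\begin{lemma}\label{lm:IR}
For $t\ge t_*$, we have $M(t)\lesssim e^{-(t-t_*)}$.
\end{lemma}

\begin{proof}
By \eqref{eq:ward} and Proposition \ref{prop:id}(3), $\E[\bar FJ]=M-S$ and $\E|J|^2\le M$. By \eqref{eq:LY},
\[
\E|F|^2\le\|r\|_4\|v\|_4\|v\|_2\lesssim M^{3/2}S^{1/2}.
\]
The Cauchy--Schwarz inequality now gives $(M-S)^2\lesssim M^{5/2}S^{1/2}$. As $M\le M(t_*)\lesssim1$, this implies both
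\[
2S\ge\gamma(1+\gamma)M\qquad\text{and}\qquad S\ge M-CM^{3/2},
\]
where $\gamma>0$ is an absolute constant.

By \eqref{eq:M}, the first inequality says that $(\frac d{dt}-1-\gamma)(\dot M+\gamma M)\ge0$. Since $M$ and $\dot M=2\Re\E\ell$ are bounded in $t$, this forces $\dot M+\gamma M\le0$. Hence $M\lesssim e^{-\gamma(t-t_*)}$.

The second inequality says that $(\frac d{dt}-2)(\dot M+M)\ge-CM^{3/2}$. We integrate from $t$ to infinity and use the monotonicity of $M$, obtaining $\dot M+M\le CM^{3/2}$. Thus $\frac d{dt}\log M\le-1+Ce^{-\gamma(t-t_*)/2}$, and the lemma follows.
\end{proof}

\subsection{The Main Theorem}

\begin{theorem}\label{thm:main}
There are absolute constants $C$ and $\beta_0$ such that the following holds for $\beta\ge\beta_0$ and $\xi=\beta^{-1}e^{\pi^2\beta}$. For every integer $1\le d\le\xi$,
\[
\Big|\pi^2\beta\,G(d)-\log\frac\xi d-\log\log\frac{e\xi}d\Big|\le C .
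\]
Moreover,
\[
\frac1C\,\frac{e^{\pi^2\beta}}{\beta^2}\le\sum_{d\in\Z}G(d)\le C\,\frac{e^{\pi^2\beta}}{\beta^2},
\]
and in particular $\beta\,G(d)\le C\xi/d$ for all $d\ge1$.
\end{theorem}

\begin{proof}
By \eqref{eq:M},
\[
\frac{2\pi y\,M(\log y)}{R}=\sum_d\frac{4y^2}{d^2+4y^2}\,G(d),
\]
which increases to $\chi$ as $y\to\infty$. So \eqref{eq:end} gives $\chi\gtrsim\xi/R$, and Lemma \ref{lm:IR} gives $\chi\lesssim\xi/R$. The last assertion follows because $G$ is non-increasing.

For the pointwise estimate, let $q(s)=R\,G(\lceil s\rceil)$ for $s>0$, and let
\[
N(y)=\int P_{2i}(s)\,q(y|s|)\,ds=M(\log y)+O(R/y).
\]
Since $q$ is non-increasing, the range $1/4\le|s|\le1$ shows that $q(y)-q(2y)\lesssim N(y)-N(8y)$. For $y\ge R^2$ this is $O(1)$, by Theorem \ref{thm:flow} and \eqref{eq:end}. For $y\le R^2$ we have $q(y)-q(2y)=O(1)$ by Lemma \ref{lm:base}. Hence $|q(y|s|)-q(y)|\lesssim1+\big|\log|s|\big|$, and so $q(y)=N(y)+O(1)$.

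Theorem \ref{thm:flow}, together with Lemma \ref{lm:base} for $d\le R^2$, now gives
\[
R\,G(d)=\mu(\log d)+O(1)\qquad(1\le d\le e^{t_*}).
\]
By \eqref{eq:mu}, $\frac12\mu(\log d)=\log(\xi/d)+\log\log(e\xi/d)+O(1)$, which proves the claim in this range. For $e^{t_*}\le d\le\xi$, all three terms in the claim are bounded.
\end{proof}

\appendix
\section{Proofs of the Window Estimates}

\begin{proof}[Proof of Lemma \ref{lm:mom}]
We condition on the shift and treat the two bounds together.

For the first, let $h_z(x)=-y/(\pi(x-z-\frac12))$ and $\nabla h(x)=h(x+1)-h(x)$. Then $\nabla h_z-P\bar b$ has $\ell^1$ norm $O(y^{-2})$, so $V_a:=X(\nabla h_{a+iy})$ differs from $v(a+iy)$ by $O(1)$. For $f=\nabla h$, the integral in Proposition \ref{prop:known}(2) is $O(\|h\|_{\ell^2}\|\nabla h\|_{\ell^2})$, and that inequality extends to combinations of the $\nabla h_z$ by truncation. If $z,z'$ have height $y$ and $|z-z'|=sy$, then
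\[
\sum_x|h_zh_{z'}|\lesssim y(1+s)^{-1/2},\qquad\sum_x|\nabla h_z\nabla h_{z'}|\lesssim y^{-1}(1+s)^{-1/2}.
\]
In this case put $\rho=p^2y$, and let $\theta$ be a large constant.

For the second bound, let $V_x=X_{x+d}-X_x$. The quadratic form in Proposition \ref{prop:known}(2) then has entries $K(j+d)+K(j-d)-2K(j)$, where $j=x-x'$. By \eqref{eq:K}, these are $O(\log 2d)$ for $j=0$ and $O(d/|j|)$ for $|j|\ge2d$. In this case put $\rho=p^2d$ and $\theta=C\log(2d)$.

In both cases, take $n\le p$ points $a_1,\dots,a_n$ at mutual distance at least $\rho$. Bounding the quadratic forms by their row sums shows that $(V_{a_j})_{j\le n}$ is a sub-Gaussian vector, with variance proxy a small multiple of $\theta$. Integrating its Laplace transform against a Gaussian measure gives
\begin{equation}\label{eq:subg}
\E\exp\Big(\sum_{j\le n}|V_{a_j}|^2/\theta\Big)\le2^n .
\end{equation}

Let $Q$ be the window measure of the set $\{a:|V_a|^2>\lambda\theta\}$. Then $\E Q^p$ is the probability that $p$ independent samples from the window all lie in this set. Call a sample new if it is at distance at least $\rho$ from all earlier ones. Given the earlier samples, it fails to be new with probability $O(p\rho/L)$. By \eqref{eq:subg}, any $n$ new samples all lie in the set with probability at most $(2e^{-\lambda})^n$. Summing over which samples are new gives $\|Q\|_p\lesssim e^{-\lambda}+p\rho/L$.

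Writing $\av\cdot$ for either window average, we have
\[
\av{|V|^8}^{1/4}\le\lambda\theta+\av{|V|^{16}}^{1/8}Q^{1/8},
\]
and \eqref{eq:subg} with $n=1$ gives $\|\av{|V|^{16}}^{1/8}\|_{2p}\lesssim p\theta$. The lemma follows from H\"older's inequality with $\lambda=8\log p$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:noise}]
Let $z,z'$ have height $y$, with $|z-z'|=sy$. Let $g$ be $b_{z'}-1$ or its conjugate, so that $g=\pm2iy/(x-\zeta)$ with $\zeta\in\{z',\bar z'\}$. The function
\[
f_0(x)=\frac{y}{|x-z||x-z'|}
\]
varies by a bounded factor over distances $y$, and $\int f_0\lesssim(1+s)^{-1/2}$. By \eqref{eq:LY}, $\|X(f)\|_q\lesssim\sqrt{q\mu}\,(1+s)^{-1/2}$ whenever $|f|\lesssim f_0$. This bounds $\delta_gu$, $\delta_gv$ and $\delta_g\bar v$. By \eqref{eq:var} and \eqref{eq:trace}, $\delta_gJ$ is a constant multiple of
\[
X(f)\cdot X(f)-R\sum_xf(x)^2,\qquad f(x)=\frac{y}{(x-\bar z)(x-\zeta)} .
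\]
Since $y\ge R^2$, we get $\|\delta_gJ\|_q\lesssim q\mu(1+s)^{-1/2}$, and the same bound holds for $\bar J$. Taking $z'=z$ and $\Phi=J^{q-1}\bar J^q$ in \eqref{eq:ward} gives, for integers $q\ge1$,
\[
\|J\|_{2q}^2\le2q\big(\|\delta_bJ\|_q+\|\delta_b\bar J\|_q\big)\lesssim q^2\mu .
\]

Each $\cN=\cN_j$, and the corresponding $B$, is a rotation invariant polynomial of bounded degree in $u,v,\bar v,J,\bar J$, with coefficients $O(\mu)$. By the product rule and H\"older's inequality,
\[
\big\|\,|B(z')|\big(|\delta_{b_{z'}}\cN(z)|+|\delta_{b_{z'}}\bar\cN(z)|\big)\big\|_q\lesssim(q\mu)^C(1+s)^{-1/2}.
\]
Let $\Xi$ be the average of the random variable on the left over $z$ and $z'$ in the window. Then $\|\Xi\|_q\lesssim(q\mu)^C(y/L)^{1/2}$. By \eqref{eq:ward}, $\E[\cN(z')\Phi]=\E[B(z')\,\delta_{b_{z'}}\Phi]$ for rotation invariant $\Phi$. We put $V=\av\cN$, take $\Phi=V^{q-1}\bar V^q$, and average over $z'$. This gives
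\[
\E|V|^{2q}\le2q\,\E\big[|V|^{2q-2}\,\Xi\big].
\]
Hence $\|V\|_{2q}^2\le2q\|\Xi\|_q$, which proves the lemma.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lm:base}]
A wider Poisson window is an average of translates of a narrower one, so we may take $L=L(t)$. Then $R^2\le y\le R^C$ and $L\asymp yR^\kappa$. Write $O^*(s)$ for a random variable whose $L^p$ norm is at most $s(\log R)^C$. Lemma \ref{lm:mom}, applied with exponent $2p$, gives
\begin{equation}\label{eq:inc}
\big[|\sigma_{x+d}-\sigma_x|^j\big]=O^*(R^{-j/2})\qquad(j\le4,\ |d|\le yR^5).
\end{equation}
We claim that, for $1\le d\le yR^2$,
\begin{equation}\label{eq:sw}
[1-\cos(\phi_{x+d}-\phi_x)]=\frac{K(d)}\beta+O^*(R^{-2}),\qquad[\sin(\phi_{x+d}-\phi_x)]=O^*(R^{-3/2}).
\end{equation}
The same estimates then hold for negative $d$ by reflection.

For the first estimate, label the sites by integers and let $g(x)=K(x)-K(x-d)$. Then
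\[
\sum_{x'\ne x}\frac{g(x)-g(x')}{(x-x')^2}=\mathbf 1_{x=d}-\mathbf 1_{x=0},\qquad g(d)-g(0)=2K(d),\qquad\sum_xg(x)^2\lesssim d .
\]
Put $w_x=\sum_{x'\ne x}|g(x)-g(x')|/(x-x')^2$. By \eqref{eq:K},
\[
w_x\lesssim\frac{\log(2+|x|)}{1+|x|}+\frac{\log(2+|x-d|)}{1+|x-d|},\qquad\text{and}\qquad w_x\lesssim\frac{d\log|x|}{x^2}\quad\text{for }|x|\ge4d .
\]
Thus $\sum w_x\lesssim\log^2R$, and the terms with $|x|>yR^5$ contribute $O(R^{-2})$. Let $\eta_x=\sin(\phi_x-\phi_0)$. Since
\[
\sin(\phi_x-\phi_{x'})=\eta_x-\eta_{x'}+O\big(|\sigma_x-\sigma_0|^3+|\sigma_{x'}-\sigma_0|^3\big),
\]
we have $J(g)=\beta\eta_d+O\big(\beta\sum_xw_x|\sigma_x-\sigma_0|^3\big)$. Let $V$ be the window average of the translates of
\[
\eta_dJ(g)-\delta_g\eta_d=\eta_dJ(g)-2K(d)\cos(\phi_d-\phi_0).
\]
We have $\eta_d^2=2(1-\cos(\phi_d-\phi_0))+O(|\sigma_d-\sigma_0|^4)$, so \eqref{eq:inc} yields
\[
V=2\beta\,[1-\cos(\phi_{x+d}-\phi_x)]-2K(d)+O^*(R^{-1}).
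\]
By \eqref{eq:ward}, $\E[V\Phi]=\E\sum_x\gamma_x\,\partial\Phi/\partial\phi_x$, where $\gamma_x$ is a window average of translates of $g$ with random coefficients of modulus at most one. The Cauchy--Schwarz inequality gives $|\gamma_x|\lesssim(d/L)^{1/2}$. Also $\sum_x|\partial V/\partial\phi_x|\lesssim R\log^2R$. Taking $\Phi=V^{2p-1}$, we obtain
\[
\|V\|_{2p}^2\lesssim pR\,(\log R)^2(d/L)^{1/2}\le R^{-2}.
\]
This proves the first estimate in \eqref{eq:sw}. Its expectation, with $y=R^2$, is the assertion about $G(d)$.

For the second estimate, let $s(d)=[\sin(\phi_{x+d}-\phi_x)]$. The same expansion of the sine and \eqref{eq:inc} give
\[
s(d)=\tfrac12s(2d)+O(d/L)+O^*(R^{-3/2})\qquad(d\le yR^5).
\]
We iterate this $\lceil2\log_2R\rceil$ times and use $|s|\le1$. This proves \eqref{eq:sw}.

Finally, $r$ and $\Theta$ are sums of $X\cdot X'$ and $X\wedge X'$ against kernels $k_z(x,x')$ satisfying $\sum_{x'}|k_z(x,x')|\lesssim P_z(x)\log|x-z|$. In $\av r$ and $\av\Theta$ we may therefore replace the weight $P_{iL}(a)$ by $P_{iL}(x)$, at a cost $O(R(y/L)\log^2L)=O(1)$. The integral of $k_{a+iy}(x,x+d)$ over $a$ equals $P_{2iy}(d)$ for $r$, and is $O\big(y/(|d|(|d|+y))\big)$ for $\Theta$. In both cases the terms with $|d|>yR^2$ contribute $O(1)$. By \eqref{eq:K} and \eqref{eq:sw}, up to errors bounded in $L^p$,
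\[
\av r=\sum_dP_{2iy}(d)\big(R-2\pi^2K(d)\big)=R-2\log y,\qquad\av\Theta=0 .
\]
Since $\mu(t)=R-2t+O(1)$ for $t\le t_0$, the proof is complete.
\end{proof}

\end{document}
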